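\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title{Universal singular exponents for spin systems on planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Positive catalytic equations explain why so many classes of planar maps grow like $c\,n^{-5/2}\rho^{-n}$. We extend this explanation to maps that carry a general spin system, for which no exact solution is available. If the contours of the system have an exponential moment, then at any temperature the exponent is $5/2$, $5/3$ or $3/2$. For finite range interactions with constant ground states we verify this condition at low temperature and prove that the exponent is $5/2$ in every external field. We also show that the phase diagram obeys the Gibbs phase rule. The spin counts satisfy a central limit theorem where one phase is stable, and have Airy fluctuations of order $n^{2/3}$ where several phases coexist.
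\end{abstract}

\maketitle

\section{Introduction}

By a map we mean a connected multigraph drawn without crossings on the oriented sphere, with one side of one edge chosen as the root. Tutte \cite{Tu} counted maps with $n$ edges, and his formula has the asymptotic form
\begin{equation}\label{univ}
c\,n^{-5/2}\rho^{-n}.
\end{equation}
The same form was later found for a long list of other classes \cite{BFSS}. Drmota, Noy and Yu \cite{DNY} gave a reason: \eqref{univ} holds for positive non-linear polynomial equations of order one with a catalytic variable. Higher orders were treated by Drmota and Hainzl \cite{DH} and by Contat and Curien \cite{CC}.

In statistical physics universality means more than this. Give each vertex $v$ a colour $\sigma(v)\in\{1,\dots,r\}$ and consider
\begin{equation}\label{spin}
M_n=\sum_{\text{maps with $n$ edges}}\ \sum_{\sigma}\ \prod_{v}t_{\sigma(v)}\prod_{\text{edges }vv'}J_{\sigma(v)\sigma(v')}.
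\end{equation}
The matrix $J$ is the interaction and $t$ is the external field. One expects that the spins can only produce a new exponent by developing long range correlations, or by making the map split into many small pieces. This has been confirmed for exactly solved models such as the Ising model \cite{BK,BBM,AMS,To}. For general $J$ the root edge decomposition needs non-commuting catalytic variables, and no solution is known. The analysis of such equations in \cite{GMS} concerns small values of the counting variable and does not reach the singularity.

The aim of this paper is to determine the exponent without solving the model. We use contours, in the spirit of Pirogov and Sinai \cite{PS}.

A \emph{configuration} is a map with coloured vertices and a set of \emph{marked} edges that includes all bichromatic edges. The other edges are \emph{plain}. Regard the faces as separate polygons and glue them along the marked edges only. The connected pieces, with the colours of their corners, are the \emph{contours}. A contour $\Gamma$ has $e(\Gamma)$ marked edges, and its size $|\Gamma|$ is the sum of its face degrees. The dual of $\Gamma$ is a map with $e(\Gamma)$ edges and with one dangling half-edge, or \emph{leg}, for each plain side. We call the faces of this dual map \emph{holes}. Each hole has a colour, and its \emph{length} is the number of legs in it. A hole of length $0$ is a vertex all of whose edges are marked.

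Choose weights $t_a>0$ and arbitrary contour weights $\omega(\Gamma)\ge0$. A configuration has weight $\prod_vt_{\sigma(v)}\prod_\Gamma\omega(\Gamma)$. Let $M_n$ be the total weight of the configurations with $n\ge1$ edges, and put $M(z)=\sum M_nz^n$. This covers \eqref{spin} and many other interactions; see Section~\ref{sec:ex}. We always assume that $M(z)$ has radius of convergence $\rho>0$ and that the following holds.
\begin{itemize}
\item There is a set $D$ of positive integers, containing an element $\ge3$, such that $\omega(\Gamma)=0$ unless all face degrees of $\Gamma$ are in $D$. For $k\in D$, the $k$-gon of colour $a$ without marked edges has weight $g_{a,k}>0$.
\item Any two colours occur on plain edges of a common configuration of positive weight.
\end{itemize}
Put $d=\gcd(D)/2$ if all elements of $D$ are even, and $d=\gcd(D)$ otherwise. Then $M_n=0$ unless $d\mid n$.

A \emph{disc} is a configuration whose root face has only plain edges and carries no weight. Let $W_{a,\ell}(z)$ count the discs whose root face has colour $a$ and degree $\ell\ge1$. Put $W_{a,0}=t_a$ and $W_a(u)=\sum_\ell W_{a,\ell}u^\ell$. We give a hole of colour $a$ and length $\ell$ the weight $w_{a,\ell}$, where $w_{a,0}=t_a$, and define
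\[
P(z,t,w)=\sum_\Gamma\omega(\Gamma)z^{e(\Gamma)}\prod_{\text{holes}}w,\qquad
Q_{a,k}(z,t,w)=\sum_\Gamma\omega(\Gamma)z^{e(\Gamma)}\prod_{\text{other holes}}w .
\]
The first sum is over contours rooted at a side of a polygon. The second is over contours rooted at a leg in a hole of colour $a$ and length $k$, and this hole is left out of the product.

\begin{prop}\label{P1}
We have $M(z)=P(z,t,W)$ and, for $1\le a\le r$,
\begin{equation}\label{cat}
\boxed{W_a(u)=t_a+zu^2W_a(u)^2+zu\sum_{k\ge1}Q_{a,k}(z,t,W)\,\Delta^{k-1}W_a(u)},
\end{equation}
where $\Delta W(u)=(W(u)-W(0))/u$.
\end{prop}

This is a positive catalytic system, but it has infinite order and its coefficients involve all the unknowns. Some condition is needed, since the critical Ising model has exponent $7/3$ \cite{BK}. We say that the model has \emph{small contours} if, for some $\lambda>1$, the series $M(\rho)$ converges after each configuration has been given the extra factor $\lambda^{|\Gamma_0|}$, where $\Gamma_0$ is the contour at the root.

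\begin{theo}\label{T1}
Suppose that the model has small contours. Then $M(z)$ has a convergent Puiseux expansion at $\rho$ of one of the following types, where $Z=1-z/\rho$:
\begin{enumerate}
\item[(i)] $M(z)=a_0+a_2Z+a_3Z^{3/2}+\cdots$ with $a_3>0$,
\item[(ii)] $M(z)=a_0+a_2Z^{2/3}+\cdots$ with $a_2<0$,
\item[(iii)] $M(z)=a_0+a_1Z^{1/2}+\cdots$ with $a_1<0$.
\end{enumerate}
Furthermore there is $c>0$ such that
\[
M_n\sim c\,n^{-\alpha}\rho^{-n}\qquad(d\mid n,\ n\to\infty),
\]
with $\alpha=5/2$, $5/3$ and $3/2$, respectively.
\end{theo}

There is no small parameter in Theorem~\ref{T1}, and all three cases occur (Example~\ref{necks}). At low temperature the condition is automatically satisfied and only the first case remains.

\begin{theo}\label{T2}
For all $D$, $r$ and $K\ge1$ there is $\varepsilon_0>0$ with the following property. Suppose that $1/K\le g_{a,k}\le K$ for $k\in D$, and that for some $\varepsilon\le\varepsilon_0$
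\begin{equation}\label{peierls}
\omega(\Gamma)\le\varepsilon^{e(\Gamma)}\qquad\text{whenever }e(\Gamma)\ge1 .
\end{equation}
Then for every positive $t$ with $t_1+\dots+t_r=1$ the model has small contours and is of type \textup{(i)}. In particular $M_n\sim c\,n^{-5/2}\rho^{-n}$ for $d\mid n$.
\end{theo}

Condition \eqref{peierls} is the usual Peierls condition. No symmetry between the colours is required, and the fields at which a first order phase transition takes place are included. In Theorem~\ref{T3} we determine the phase diagram and the limit laws of the colour counts. At a phase transition the central limit theorem, familiar from \cite{DNY}, is replaced by the map-Airy law.

Several ingredients come from earlier work. For one colour, configurations are essentially Borot's stuffed maps, and Proposition~\ref{P1} is a coloured version of his substitution formula \cite{Bo}, which extends the gasket decomposition of \cite{BBG}. The three exponents were found in solvable examples in \cite{DDSW,ADJ}; see also \cite{Bon}. Compact Jacobians were used for infinite positive systems in \cite{DGM}, where the system is analytic at the critical point. The main point here is that it is not: up to $r$ singularities of type $3/2$ can collide and feed into one another. As far as we know, the literature contains no counterpart of Theorems~\ref{T1}--\ref{T3} for general interactions. We do not treat critical points with large contours, or non-constant ground states.

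Section~\ref{sec:ex} gives applications. Proposition~\ref{P1} and Theorem~\ref{T1} are proved in Section~\ref{sec:T1}, and Theorem~\ref{T2} in Section~\ref{sec:T2}. Section~\ref{sec:lim} is devoted to limit laws and the phase diagram.

\section{Examples}\label{sec:ex}

\subsection{The Peierls condition}

\begin{ex}[Nearest neighbour interactions]\label{nn}
In \eqref{spin} let $J$ be positive and symmetric with $J_{aa}=1$. We mark exactly the bichromatic edges, so that $\omega(\Gamma)$ is the product of their weights. Theorem~\ref{T2} applies as soon as $J_{ab}\le\varepsilon_0$ for all $a\ne b$. We may take all planar maps, triangulations, or any other set of face degrees. The Potts and clock models are special cases.
\end{ex}

\begin{ex}[Finite range interactions]
Let $D$ be finite, fix $p\ge1$, and measure distances between faces in the dual graph. The ball $B(f)$ consists of the faces at distance $\le p$ from $f$, glued along the edges of the faces at distance $<p$. We give a coloured map the weight
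\[
\prod_vt_{\sigma(v)}\prod_fe^{-U(B(f))},
\]
where the real function $U\ge-U_0$ may depend on the shape of the ball as well as on its colours. Assume that $|U|\le\eta$ on monochromatic balls, and that $U(B(f))\ge\beta$ if $f$ is \emph{mixed}, that is, not monochromatic.

Take out a factor $e^{-\eta}$ for each face. For monochromatic balls write $e^{\eta-U}=1+\chi$, where $0\le\chi\le e^{2\eta}-1$, and expand the product. This gives a sum over sets of selected faces. Mark the edges of all faces at distance $<p$ from a selected face or at distance $<2p$ from a mixed face. Shortest paths that realise these distances cross marked edges only, so the marking rule can be checked inside each contour. Every selected or non-monochromatic ball lies in one contour. Hence the sum over the selections that give a fixed marking factorises over contours.

Each selected or mixed face accounts for at most $c_1$ marked edges. Thus, for $\eta\le1/3$ and $\beta\ge0$,
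\[
\omega(\Gamma)\le c_2^{\,e(\Gamma)}\max(e^{-\beta},e^{2\eta}-1)^{e(\Gamma)/c_1},
\]
where $c_1,c_2$ depend on $D,p,U_0$ only. Plain edges of two given colours occur together on maps of large diameter. So Theorem~\ref{T2} applies for large $\beta$ and small $\eta$.
\end{ex}

\begin{ex}[High temperature]
Put spins from any probability space on the faces, and give each edge a symmetric weight $1+\chi(\sigma,\sigma')$ with $0\le\chi\le\varepsilon_0$. After rescaling $z$, every bounded pair interaction has this form at high temperature. Expand the product, mark the edges that contribute $\chi$, and integrate over the spins. We obtain \eqref{peierls} with $r=1$.
\end{ex}

\subsection{The three exponents}

\begin{ex}\label{necks}
The following is a version of the model of \cite{DDSW}. Let $r=1$, $t_1=1$ and $D=\{4\}$. The plain quadrangle has weight $1$. The only other contour is a ring of two quadrangles with two holes of length $2$, and it has weight $\eta$. The contours are clearly small. In the notation of Section~\ref{sec:T1} we have, at $z=\rho$,
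\[
W_{1,2}=R-R^3,\qquad\nu=\eta\rho^2R^2,\qquad R=\rho\bigl(1+3R^2+\nu(1-R^2)\bigr).
\]
Hence $\eta=\nu\bigl((1+\nu)R^{-2}+3-\nu\bigr)^2$. Moreover $\kappa=1-\rho(1-3R^2)/R$, and the proof of Theorem~\ref{T1} shows that $\max(\nu,\kappa)=1$. It follows that $\alpha=5/2$ for $\eta<64$, $\alpha=5/3$ for $\eta=64$, and $\alpha=3/2$ for $\eta>64$.
\end{ex}

\section{Proofs of Proposition~\ref{P1} and Theorem~\ref{T1}}\label{sec:T1}

If all elements of $D$ are even, then no disc or hole of odd length occurs. In this \emph{bipartite case} we discard contours with an odd hole, and all lengths $k,\ell$ are understood to be even.

\subsection{Proof of Proposition~\ref{P1}}

We work in the dual map. Consider a hole of the root contour with colour $a$ and length $\ell\ge1$. If we shrink everything outside it to one vertex, we obtain the dual of a disc counted by $W_{a,\ell}$. Its root is chosen by a fixed rule that depends on the rooted contour only. These discs are arbitrary and determine the configuration. This gives $M=P(z,t,W)$.

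Now take a disc of length $\ell\ge1$, and let $o$ be the vertex dual to its root face. If the root edge is a loop at $o$, it separates two discs of total length $\ell-2$. Otherwise it is a leg of a contour $\Gamma$, and it lies in a hole of colour $a$ and of some length $k$. The other holes of $\Gamma$ are filled as before, which gives the factor $Q_{a,k}$. Shrinking $\Gamma$, these holes and the root edge into $o$ leaves an arbitrary disc of length $\ell+k-2$. Therefore
\begin{equation}\label{rec}
W_{a,\ell}=z\sum_{i+j=\ell-2}W_{a,i}W_{a,j}+z\sum_{k\ge1}Q_{a,k}W_{a,\ell+k-2},
\end{equation}
which is \eqref{cat}.\qed

\subsection{Maps with face weights}

Let $F_\ell(\tau,q)$ count ordinary maps with root face of degree $\ell$, with weight $\tau$ for each vertex and $q_k$ for each other face of degree $k$. Equation \eqref{rec} is Tutte's recurrence for such maps, with an additional edge weight $z$. By Euler's formula,
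\begin{equation}\label{sub}
W_{a,\ell}=z^{-1}F_\ell(\tau_a,q_a),\qquad\tau_a=zt_a,\quad q_{a,k}=zQ_{a,k}(z,t,W).
\end{equation}

We use the following known formulas; see \cite{BDG} and \cite[Chapter 2]{Bou}. Put $\Omega=x+S+R/x$, and let $R,S$ be the power series in $\tau,q$ defined by
\begin{equation}\label{RS}
R=\tau+\Phi,\quad S=\Psi,\qquad\Phi=\sum_kq_k[x^{-1}]\Omega^{k-1},\quad\Psi=\sum_kq_k[x^0]\Omega^{k-1}.
\end{equation}
Then
\begin{equation}\label{der}
\partial_\tau F_\ell=[x^0]\Omega^\ell,\qquad k\,\partial_{q_k}F_\ell=\sum_{j\ge1}j\,[x^j]\Omega^\ell\,[x^{-j}]\Omega^k .
\end{equation}
The series $R-\tau$ counts maps with a distinguished vertex, which has no weight, and a root edge pointing towards it. We have $S=0$ in the bipartite case and $S>0$ otherwise. In both cases $\partial_{q_k}F_\ell$ is a non-zero polynomial in $R,S$ with non-negative coefficients, and it is divisible by $R$.

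A map with $n_k$ inner faces of degree $k$ has $1+\ell/2+\sum(k/2-1)n_k$ vertices. Hence
\begin{equation}\label{euler}
(\ell+2)F_\ell=2\tau\,\partial_\tau F_\ell-\sum_k(k-2)q_k\,\partial_{q_k}F_\ell ,
\end{equation}
and by \eqref{der} this expresses $F_\ell$ explicitly in terms of $\tau,q,R,S$.

Put $G_j=\sum_k(k-1)q_k[x^j]\Omega^{k-2}$. The symmetry $x\mapsto R/x$ gives $\Phi_R=\Psi_S=G_0$, $\Psi_R=G_1$ and $\Phi_S=RG_1$. For non-negative arguments the Jacobian of \eqref{RS} therefore has spectral radius $\kappa=G_0+\sqrt R\,G_1$, with left eigenvector $(1,\sqrt R)$. It follows that
\begin{equation}\label{dR}
(1-\kappa)(\mathrm dR+\sqrt R\,\mathrm dS)=\mathrm d\tau+\sum_k\pi_k\,\mathrm dq_k,
\end{equation}
where $\pi_k=[x^{-1}]\Omega^{k-1}+\sqrt R\,[x^0]\Omega^{k-1}>0$.

Finally put $\gamma=S+2\sqrt R$. Substituting $\sqrt R\,x$ for $x$ and using $\binom j{\lfloor j/2\rfloor}\ge2^j/(j+1)$, we get
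\begin{equation}\label{bounds}
\partial_\tau F_\ell\le\gamma^\ell,\qquad\partial_{q_k}F_\ell\le\gamma^{k+\ell},\qquad\pi_k\le\gamma^k,\qquad\sum_{k\ge2}q_k\gamma^{k-2}\le\kappa .
\end{equation}
We write $R_a,S_a,\kappa_a,\gamma_a$ for these quantities at $(\tau_a,q_a)$.

\begin{lemma}\label{L1}
In every model $\rho$ is finite, and $R_a$, $S_a$, $W_{a,\ell}$ converge at $z=\rho$. At this point
\[
\kappa_a\le1,\qquad W_{a,\ell}\le t_a\gamma_a^\ell,\qquad\lim_{\ell\to\infty}W_{a,\ell}^{1/\ell}=\gamma_a .
\]
\end{lemma}

\begin{proof}
For $k\in D$ we have the coefficientwise inequalities $M\ge g_{a,k}W_{a,k}$, $W_{a,\ell}\ge zg_{a,k}W_{a,\ell+k-2}$ and $W_{a,\ell}\ge zt_aW_{a,\ell-2}$. So all $W_{a,\ell}$ converge for $z<\rho$. The same is true of their derivatives in $t_a$, since a map with $n$ edges has at most $n+1$ vertices. By \eqref{der} with $\ell=1,2$, it is then true of $R_a$ and $S_a$.

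Differentiating in $z$, we see from \eqref{dR} that $\kappa_a<1$ for $0<z<\rho$. Hence $zg_{a,k}\gamma_a^{k-2}\le1$ for a fixed $k\ge3$ in $D$. As $\gamma_a^2\ge4zt_a$, both $\rho$ and $\gamma_a$ are bounded, and we may let $z\to\rho$. The last two claims follow from $F_\ell=\int_0^\tau[x^0]\Omega^\ell\,\mathrm d\tau'$, because $([x^0]\Omega^\ell)^{1/\ell}\to\gamma$ and $\gamma$ is increasing and left continuous in $\tau$.
\end{proof}

We call the colour $a$ \emph{stable} if $\kappa_a=1$ at $z=\rho$, and write $C=C(t)$ for the set of stable colours.

\subsection{Proof of Theorem~\ref{T1}}

We first bring \eqref{sub} into a normal form. We then study its linear part, expand the solution at $\rho$, and exclude other dominant singularities. Values at $z=\rho$ and at the given field $t^\circ$ carry the superscript $\circ$, except that we write $\gamma_a$ for $\gamma_a^\circ$.

\subsubsection{\textbf{A normal form}}
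Put $\mu=\lambda^{1/3}$. Let $X$ be the Banach space of sequences $w=(w_{a,\ell})_{\ell\ge1}$ with $w_{a,\ell}=o((\mu\gamma_a)^\ell)$, with the weighted supremum norm. The space $X'$ of sequences that are $O((\sqrt\mu\,\gamma_a)^\ell)$ embeds compactly in $X$. Let $Y_a$ be the space of sequences $(q_k)$, indexed by the $k$ with $q^\circ_{a,k}>0$, with norm $\sum|q_k|(\mu\gamma_a)^k$. For the other $k$ the series $Q_{a,k}$ vanishes identically.

By Lemma~\ref{L1} we have $\gamma_a^\ell=O(\mu^\ell W^\circ_{a,\ell})$. So if $|w|\le W^\circ$ coordinatewise, then all $w'$ close to $w$ in $X$ satisfy $|w'_{a,\ell}|\le\mu^{2\ell+1}W^\circ_{a,\ell}$. Allow also $|z|\le\mu\rho$ and $|t_a|\le\mu t_a^\circ$. A contour has at most $e(\Gamma)+1$ holes, so its term in $P$ grows by a factor of at most $\mu^{3|\Gamma|}=\lambda^{|\Gamma|}$. The same bound, up to a constant, applies to its term in the norm of $Q_a=(Q_{a,k})_k$. Since contours are small, $P$ and $Q_a$ are analytic near each such point, with values in $\mathbb C$ and $Y_a$.

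Fix a colour and omit its index. We call $(\tau,q)$ \emph{dominated} if $|\tau|\le\tau^\circ$ and $|q_k|\le q_k^\circ$ for all $k$. On dominated points the series $R$, $S$ and $F=(F_\ell)$ converge and are continuous.

\begin{lemma}\label{L2}
\textup{(a)} Let $(\tau,q)$ be dominated, and suppose that $\kappa^\circ<1$ or $|R(\tau,q)|<R^\circ$. Then at nearby dominated points $F$ agrees with an analytic $X'$-valued function, whose derivatives at $(\tau,q)$ are given by \eqref{der}.

\textup{(b)} Suppose that $\kappa^\circ=1$. At non-negative dominated points close to $(\tau^\circ,q^\circ)$ we have
\[
F=A(\tau,q)+\delta^{3/2}B(\tau,q),\qquad\delta=T(q)-\tau\ge0,
\]
where $T$ is analytic and $A,B$ are analytic with values in $X'$. At $(\tau^\circ,q^\circ)$ the derivatives of $A$ are given by \eqref{der}, all coordinates of $B$ are positive, and $\partial_{q_k}T=-\pi_k$.
\end{lemma}

\begin{proof}
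The functions $\Phi,\Psi$, and the expression for $F$ given by \eqref{euler}, are analytic in $(\tau,q,R,S)$ for $|S|+2|R|^{1/2}<\sqrt\mu\,\gamma$. Since $q_k^\circ>0$ for some $k\ge3$, $\kappa$ is strictly increasing in $R$. So in (a) the Jacobian of \eqref{RS} has spectral radius $<1$, and the implicit function theorem applies. For small $\eta>0$, the point $(1-\eta)(\tau,q)$ stays dominated under small changes of finitely many coordinates. Hence \eqref{der} holds there, and by continuity at $(\tau,q)$.

In (b), either $S=0$, or $G_1>0$ and hence $\Psi_S<1$. In the latter case we solve $S=\Psi$ for $S=S(R,q)$, and have $S_R>0$ and $S_{RR}\ge0$. The remaining equation reads $\tau=\Theta(R,q)$ with $\Theta=R-\Phi$. Here $\Theta_R$ is a positive multiple of $1-\kappa$, and $\Theta_{RR}<0$ because $q_k^\circ>0$ for some $k\ge3$. By the Morse lemma with parameters,
\[
\tau=T(q)-s^2,
\]
where $s$ is an analytic coordinate replacing $R$, with $\partial_Rs<0$. Thus $R,S,F$ are analytic in $(s,q)$. At non-negative dominated points $\kappa\le1$, so there $s=\sqrt\delta\ge0$.

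At $(1-\eta)(\tau^\circ,q^\circ)$ the formulas \eqref{der} hold to all orders in finitely supported directions, and these directions are dense. By the identity theorem the formulas hold throughout. In particular $\partial_sF_\ell=-2s[x^0]\Omega^\ell$. So the odd part of $F_\ell$ in $s$ is divisible by $s^3$, with leading coefficient $-\frac23\partial_s[x^0]\Omega^\ell>0$. The even part is $A$. Finally $\partial_{q_k}T=-\pi_k$ follows from \eqref{dR} with $\kappa=1$.
\end{proof}

Put $z=\rho e^{-\zeta}$ and $t_a=t_a^\circ e^{y_a}$, and let $\|y\|=\max|y_a|$. The real parameter $y$ is zero until Section~\ref{sec:lim}. If $\Re\zeta\ge2\|y\|$, then every term of $W$, $\tau_a$ and $q_a$ is bounded in modulus by its value at $(\rho,t^\circ)$, since its degree in $t$ is at most twice its degree in $z$. On this set $W$ is therefore continuous with values in $X$. For small real $\zeta\ge2\|y\|$, Lemma~\ref{L2} shows that $w=W$ solves an equation
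\begin{equation}\label{NF}
\boxed{w=A(\zeta,y,w)+\sum_{a\in C}\delta_a(\zeta,y,w)^{3/2}B_a(\zeta,y,w)}.
\end{equation}
The functions $A$, $B_a$ and $\delta_a=T_a(q_a)-\tau_a$ are analytic at $(0,0,W^\circ)$. At this point $\delta_a=0$ and $\partial_\zeta\delta_a>0$. The vector $B_a$ is positive on the coordinates of colour $a$ and zero on the others, and $h=-\partial_\zeta A$ is positive in all coordinates. Unless stated otherwise, $B_a$ and all derivatives are evaluated at this point.

\subsubsection{\textbf{The linear part}}
The operator $L=\partial_wA$ is compact on $X$, since it maps boundedly into $X'$. For $j=(b,m)$ we have
\begin{equation}\label{L}
L_{(a,\ell),j}=\sum_k\partial_{q_k}F_\ell\,\partial_{w_j}Q_{a,k},\qquad-\partial_{w_j}\delta_a=\rho\sum_k\pi_k\,\partial_{w_j}Q_{a,k}.
\end{equation}
Both are non-negative, and they are positive exactly when $Q_a$ depends on $w_j$. If this happens for some $a$, we call $j$ \emph{active}.

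Say that $a$ and $b$ are \emph{linked} if $Q_a$ depends on some $w_{b,m}$ with $m\ge1$. This means that a contour of positive weight has two holes of positive length with colours $a$ and $b$, so the relation is symmetric. Along a path in the dual of a configuration, consecutive plain edges have equal or linked colours. By our standing assumption the graph of linked colours is therefore connected. Consequently, for every $i$ and every active $j$, some power of $L$ has a positive $(i,j)$ entry.

Let $\nu$ be the spectral radius of $L$. If $L\neq0$, then $\nu>0$, and the Krein--Rutman theorem \cite{KR} gives non-negative right and left eigenvectors $f\in X$ and $\varphi\in X^*$ for $\nu$. By the last paragraph $f$ is positive everywhere, and $\varphi$ is positive exactly on the active indices. We normalise by $\varphi(f)=1$.

We claim that $\nu\le1$. For $z<\rho$ close to $\rho$, let $L(z)$ be the $w$-derivative of the right side of \eqref{NF} at $W(z)$. It is compact and non-negative. The vector $W'(z)$ lies in $X$ by Cauchy's estimate, it is positive, and $L(z)W'(z)\le W'(z)$. Applying a left Krein--Rutman eigenvector shows that $L(z)$ has spectral radius at most $1$. Now $L(z)\to L$ in norm, and the spectral radius is continuous on compact operators. This proves the claim.

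If $\nu=1$, then $I-L$ is invertible on $\ker\varphi$. By the Fredholm alternative it suffices to prove injectivity. Let $v=Lv$ be real with $\varphi(v)=0$, and let $v^+$ be its positive part. Then $Lv^+\ge v^+$, and applying $\varphi$ gives equality on the active indices. So $Lv^+$ is a non-negative fixed vector of $L$, which is either zero or positive everywhere. In the second case $v$ is positive on all active indices, contrary to $\varphi(v)=0$. The same holds for $-v$, so $v=Lv=0$.

\subsubsection{\textbf{The case $\nu<1$}}
Here $C\ne\emptyset$. Otherwise $W$ and $M$ would be analytic at $\rho$, contrary to Pringsheim's theorem. Put
\[
v=(I-L)^{-1}h,\qquad\theta_a=\partial_\zeta\delta_a-(\partial_w\delta_a)v>0 .
\]
If we replace $\delta_a$ by $\max(\delta_a,0)$, then \eqref{NF} becomes a $C^1$ equation in real variables. So it has only one real solution near $W^\circ$.

To find it, substitute $\zeta=s^2$ and $w=W^\circ-s^2\tilde v$, and divide by $s^2$. The result is an equation $\tilde v=L\tilde v+h+O(s)$ that is analytic at $(s,\tilde v)=(0,v)$. By the implicit function theorem $W$ is analytic in $\zeta^{1/2}$, and
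\[
W=W^\circ-\zeta v+\zeta^{3/2}\sum_{a\in C}\theta_a^{3/2}(I-L)^{-1}B_a+\cdots .
\]
The series $P$ has non-negative coefficients and contains the terms $g_{a,k}w_{a,k}$. Hence $M=P(z,t,W)$ is of type (i).

\subsubsection{\textbf{The case $\nu=1$}}
Define
\begin{align*}
p&=\tfrac32,&H&=\sum_{a\in C}\bigl(-(\partial_w\delta_a)f\bigr)^{3/2}B_a&&\text{if }C\ne\emptyset,\\
p&=2,&H&=\tfrac12\,\partial_w^2A(f,f)&&\text{if }C=\emptyset .
\end{align*}
Every colour is linked to some colour and has an active index. So $-(\partial_w\delta_a)f>0$, and $\varphi(H)>0$ in the first case. In the second case $\varphi(H)>0$ as well, because \eqref{der} gives $\partial_{q_j}\partial_{q_k}F_\ell>0$.

For small $\zeta>0$ write $V=W^\circ-W=sf+V_1$, where $s=\varphi(V)>0$ and $V_1\in\ker\varphi$. Then \eqref{NF} gives
\[
(I-L)V_1=\zeta h+O\bigl((\zeta+\|V\|)^p\bigr).
\]
Applying $\varphi$ yields $\zeta=O(\|V\|^p)$. Then $V_1=O(\|V\|^p)$, and hence $\|V\|=O(s)$. So $\zeta=s^p\tilde\zeta$ and $V_1=s^p\tilde V$ with bounded $\tilde\zeta$ and $\tilde V$. After division by $s^p$, equation \eqref{NF} becomes
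\[
\tilde\zeta h-(I-L)\tilde V=H+O(s^{p-1}),
\]
and it is analytic in $(s^{p-1},\tilde\zeta,\tilde V)$. The left side is an isomorphism from $\mathbb C\times\ker\varphi$ onto $X$. Thus $\tilde\zeta$ and $\tilde V$ are analytic functions of $s^{p-1}$, and $\tilde\zeta(0)=\varphi(H)/\varphi(h)>0$.

Inverting $\zeta=s^p\tilde\zeta$, we find that $W$ is analytic in $\zeta^{1/3}$ if $p=3/2$, and in $\zeta^{1/2}$ if $p=2$. Moreover
\[
M(z)=M(\rho)-(\partial_wP)f\cdot\bigl(\zeta/\tilde\zeta(0)\bigr)^{1/p}+\cdots .
\]
This is type (ii) if $C\ne\emptyset$ and type (iii) if $C=\emptyset$.

\subsubsection{\textbf{The rest of the circle}}\label{circle}
Let $|z_1|=\rho$ and $z_1^d\ne\rho^d$. The series $R_a/z$ has constant term $t_a$. It contains $z^n$ whenever there is a map with $n$ edges, at least two vertices and face degrees in $D$. Every non-empty multiset of degrees with even sum and $\sum(k-2)\ge0$ is realised by such a map: in the dual, take a spanning tree and match the remaining half-edges without crossings. These $n$ have greatest common divisor $d$. Hence $|R_a(z_1)|<R_a^\circ$ for all $a$.

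By Lemma~\ref{L2}(a), equation \eqref{sub} is analytic at $z_1$. Let $L_1$ be its $w$-derivative, which is compact. Since $R$ divides $\partial_{q_k}F_\ell$, the matrix $|L_1|$ of absolute values satisfies $|L_1|\le L$, strictly in every non-zero entry of $L$. If $L_1v=v\ne0$, then $v$ has a non-zero active coordinate, and
\[
\varphi(|v|)\le\varphi(|L_1|\,|v|)<\varphi(L|v|)\le\varphi(|v|).
\]
This is impossible, so $I-L_1$ is invertible. Therefore $W$ and $M$ are analytic at $z_1$, jointly in $z$ and $y$.

As $M$ is a series in $z^d$, its dominant singularities are $d$ copies of the one at $\rho$. The transfer theorem of Flajolet and Odlyzko \cite{FO} completes the proof.\qed

\section{Proof of Theorem~\ref{T2}}\label{sec:T2}

In this section all constants depend on $D,r,K$ only. The key is the inequality $\kappa_a\le1$, which bounds the disc series at $z=\rho$ before anything is known about the singularity.

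There are at most $12^n$ maps with $n$ edges. Each has $2^n$ markings and at most $n+1$ faces. Since $\sum t_a=1$, it follows that $\rho\ge1/(24K)$. By Lemma~\ref{L1} and \eqref{bounds},
\[
\sum_{k\in D,\ k\ge2}\gamma_a^{k-2}\le K/\rho\le24K^2 .
\]
Hence $\gamma_a\le\gamma_*$ for a constant $\gamma_*$, and we can take $\gamma_*<1$ if $D$ is infinite. Some $t_a$ is at least $1/r$, and $\gamma_a^2\ge4\rho t_a$. So $\rho$ is also bounded above.

Fix $\lambda>1$, with $\lambda^2\gamma_*<1$ if $D$ is infinite. Then $\Sigma=\sum_{0\le j\le\sup D}(\lambda^2\gamma_*)^j$ is finite. A contour with $e\ge1$ marked edges is determined by a map with $e$ edges, the colours of its faces, and the number of legs in each of its $2e$ corners. It has $|\Gamma|-2e$ legs, and $|\Gamma|^2=O(\lambda^{|\Gamma|})$. For small $\varepsilon$ we conclude that
\begin{equation}\label{sum}
\sum_{\Gamma:\,e(\Gamma)\ge1}|\Gamma|^2\lambda^{|\Gamma|}\omega(\Gamma)\rho^{e(\Gamma)}\gamma_*^{|\Gamma|-2e(\Gamma)}
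=O\Bigl(\sum_{e\ge1}(12r\varepsilon\rho\lambda^4\Sigma^2)^e\Bigr)=O(\varepsilon).
\end{equation}
We have $W^\circ_{a,\ell}\le\gamma_*^\ell$ and $\sum_{k\in D}(\lambda\gamma_*)^k<\infty$. So the model has small contours.

Put $\|w\|_*=\sup|w_{a,\ell}|(\lambda\gamma_*)^{-\ell}$, which is finite on $X$. The factor $|\Gamma|^2$ in \eqref{sum} pays for the choice of a root and of one more hole. With $g_{a,k}=0$ for $k\notin D$, we therefore have at $(\rho,t^\circ,W^\circ)$, for fixed $z$,
\begin{equation}\label{small}
\sum_k\gamma_*^k|Q_{a,k}-g_{a,k}|=O(\varepsilon),\qquad\sum_k\gamma_*^k|\mathrm dQ_{a,k}|=O(\varepsilon)\bigl(\|\mathrm dw\|_*+\|\mathrm dy\|\bigr).
\end{equation}
Together with \eqref{bounds} and \eqref{L} this gives $\|Lw\|_*=O(\varepsilon)\|w\|_*$. So $\nu=O(\varepsilon)<1$, and the model is of type (i).\qed

\section{Limit Theorems for Additional Parameters}\label{sec:lim}

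Choose a configuration with $n$ edges, $d\mid n$, with probability proportional to its weight. Let $N_n\in\mathbb Z^r$ list the numbers of vertices of each colour. Let $Y_1,\dots,Y_r$ be independent random variables with
\[
\mathbb E\,e^{-sY_b}=e^{s^{3/2}}\qquad(s\ge0).
\]
This stable law of index $3/2$ is, up to sign and scale, the map-Airy law of \cite{BFSS}.

\begin{theo}\label{T3}
In Theorem~\ref{T2} suppose in addition that $g_{a,k}$ does not depend on $a$, and let $\varepsilon_0$ be small enough. For every field $t$ there are linearly independent vectors $m_a$ and probabilities $p_a>0$, indexed by the stable colours $a\in C(t)$, with the following properties. The vector $m_a$ is a positive multiple of $\mathbf e_a+O(\varepsilon)$, where $\mathbf e_a$ is the $a$-th unit vector, and $N_n/n$ converges in law to the variable that equals $m_a$ with probability $p_a$. Furthermore:
\begin{enumerate}
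\item If $C(t)=\{a\}$, then $(N_n-nm_a)/\sqrt n$ converges in law to a centred, possibly degenerate, Gaussian vector.
\item If $|C(t)|\ge2$, there are constants $\sigma_{ab}>0$ such that, conditionally on $N_n/n$ lying in a small fixed neighbourhood of $m_a$,
\[
\frac{N_n-nm_a}{n^{2/3}}\longrightarrow\sum_{b\in C(t)\setminus\{a\}}\sigma_{ab}\,Y_b\,(m_b-m_a)\qquad\text{in law}.
\]
\item For every non-empty set $C$ of colours, the fields $t$ with $C(t)=C$ form a non-empty $C^1$ submanifold of the simplex, of codimension $|C|-1$.
\end{enumerate}
\end{theo}

The last statement is the Gibbs phase rule. In the Potts and clock models of Example~\ref{nn}, all colours are stable at $t=(1/r,\dots,1/r)$ by symmetry, so the second statement applies there.

We first need asymptotics that are uniform across a phase transition. Fix a field $t^\circ$ at which the model is of type (i), and put $C=C(t^\circ)$. Let $w(\zeta,y)$ be the real $C^1$ solution of \eqref{NF}, with $\max(\delta_a,0)$ in place of $\delta_a$. Let $\delta_a(\zeta,y)$ be the value of $\delta_a$ along this solution. We define $m_a$ by the expansion
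\begin{equation}\label{delta}
\delta_a(\zeta,y)=\theta_a(\zeta-m_a\cdot y)-\sum_{b\in C}E_{ab}\max(\delta_b,0)^{3/2}+O(\zeta^2+\|y\|^2),
\end{equation}
where $E_{ab}=-(\partial_w\delta_a)(I-L)^{-1}B_b$. If $r\ge2$, then $(I-L)^{-1}B_b$ is positive in every coordinate, so $E_{ab}>0$. The function $\delta_a(\cdot,y)$ is increasing. Its zero $\psi_a(y)$ is a $C^1$ function with gradient $m_a$ at $0$. Put $\psi=\max_{a\in C}\psi_a$.

\begin{lemma}\label{L3}
For small real $y$ and $t_a=t_a^\circ e^{y_a}$, the radius of convergence is $\rho(t)=\rho e^{-\psi(y)}$, and $C(t)=\{a\in C:\psi_a(y)=\psi(y)\}$. There are constants $c_a>0$ such that, uniformly in $y$ and for $d\mid n$,
\[
M_n(t)=\rho(t)^{-n}n^{-5/2}\Bigl(\sum_{a\in C(t)}c_a+O\bigl(\|y\|^{1/2}+(n\delta_*)^{-1/2}\bigr)\Bigr).
\]
Here $\delta_*$ is the minimum of $1$ and of the numbers $\delta_b(\psi(y),y)$ with $b\in C\setminus C(t)$.
\end{lemma}

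\begin{proof}
For $\zeta>\psi(y)$ all $\delta_a$ are positive, so the local solution is real analytic in $\zeta$. It agrees with the power series for $\zeta\ge2\|y\|$. By Pringsheim's theorem the series $W_{a,\ell},R_a,S_a,M$ converge and agree with it down to $\zeta=\psi(y)$. At that point $\kappa_a=1$ exactly when $a\in C$ and $\delta_a=0$, by the proof of Lemma~\ref{L2}.

Write $w^*$ and $\delta_b^*\ge0$ for the values at $\zeta=\psi(y)$. Let $\zeta=\psi(y)+\xi$ with small $\xi$ in the sector $|\arg\xi|<2\pi/3$, and put $\eta=(|\xi|+\|y\|)^{1/2}$. Consider the ball $\|w-w^*+\xi v\|\le c|\xi|$, for a small constant $c$. On this ball $\delta_b=\delta_b^*+\theta_b\xi(1+O(c+\eta^2))$. So $|\arg\delta_b|<3\pi/4$, and the right side $\mathcal F(w)$ of \eqref{NF} is analytic.

The map $w\mapsto w+(I-L)^{-1}(\mathcal F(w)-w)$ has Lipschitz constant $O(\eta)$ on the ball and moves its centre by $O(\eta|\xi|)$. Its fixed point continues $W$ analytically to the sector, and satisfies
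\[
w=w^*-\xi v+O(\eta|\xi|),\qquad\delta_b=\delta_b^*+\theta_b\xi(1+O(\eta)).
\]

Differentiate \eqref{NF} in $\zeta$. Since $I-L$ is invertible, $zM'(z)$ is an analytic function of $\zeta,y,w$ and the roots $\sqrt{\delta_b}$, $b\in C$. Its derivative in $\sqrt{\delta_b}$ at the base point is $-\beta_b$, where
\[
\beta_b=\tfrac32\,\theta_b\,(\partial_wP)(I-L)^{-1}B_b>0 .
\]
If $\delta_b^*>0$, then $\sqrt{\delta_b}-\sqrt{\delta_b^*}=O(|\xi|/\sqrt{\delta_b^*})$. Hence
\[
zM'(z)=\mathrm{const}-\sum_{b:\,\delta_b^*=0}\beta_b\sqrt{\theta_b\xi}+O\bigl(\|y\|^{1/2}|\xi|^{1/2}+|\xi|/\sqrt{\delta_*}\bigr).
\]
In particular $M$ is singular at $\xi=0$, which identifies $\rho(t)$ and $C(t)$. By Section~\ref{circle}, $M$ is analytic and bounded in a fixed neighbourhood of the rest of the circle, away from the $d$ copies of this singularity. The contour estimates of \cite{FO} thus apply uniformly. They give the claim with $c_b=d\beta_b\sqrt{\theta_b}/(2\sqrt\pi)$.
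\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
We first show that every stable colour has $t_a\ge2/(3r)$. Choose $b$ with $t_b\ge1/r$, so that $R_b\ge\tau_b$ is bounded below by a positive constant. By \eqref{small}, the functions $\Phi,\Psi$ formed with $q_a$ and with $q_b$ differ by $O(\varepsilon)$ for $R\le R_b$ and $S\le S_b$. At $(R,S)=(R_b-\tau_b/4,S_b)$ we obtain
\[
\tfrac23\tau_b+\Phi(R,S,q_a)\le R_b-\tfrac13\tau_b+O(\varepsilon)\le R,\qquad\Psi(R,S,q_a)\le S .
\]
The second inequality is trivial in the bipartite case. Otherwise an odd element of $D$ bounds $S_b$ from below, and then an element $\ge3$ bounds $\Psi_R$ from below. So lowering $R_b$ by $\tau_b/4$ lowers $\Psi$ by more than $O(\varepsilon)$. It follows that the series $R(\tau,q_a)$ and $S(\tau,q_a)$ converge at $\tau=2\tau_b/3$. If $\tau_a<2\tau_b/3$, their derivatives at $\tau_a$ are finite, and \eqref{dR} gives $\kappa_a<1$.

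Next, \eqref{bounds} and \eqref{small} give $\|(I-L)^{-1}\partial_yA\|_*=O(1)$. Since $\delta_a=T_a(q_a)-\tau_a$, it follows that $\theta_am_a=\rho t_a\mathbf e_a+O(\varepsilon)$. So the $m_a$ have the stated form, and they are linearly independent.

We turn to the limit laws at $t=t^\circ$, using $\mathbb E\,e^{y\cdot N_n}=M_n(t^\circ e^y)/M_n(t^\circ)$. Put $p_a=c_a/\sum_{b\in C}c_b$. If $C=\{a\}$, then $\psi$ is determined by the analytic system $w=A$, $\delta_a=0$, whose Jacobian in $(w,\zeta)$ is invertible. So $\psi$ is analytic. For $y=s/\sqrt n$, Lemma~\ref{L3} gives
\[
\mathbb E\,e^{s\cdot(N_n-nm_a)/\sqrt n}\longrightarrow\exp\bigl(\tfrac12s^{\mathsf T}\psi''(0)s\bigr),
\]
which proves (1).

Let $|C|\ge2$ and $a\in C$. The cone of all $s$ with $(m_a-m_b)\cdot s>0$ for every $b\in C\setminus\{a\}$ is open and non-empty. Take $y=n^{-2/3}s$ with $s$ in this cone. For large $n$ only $a$ is stable, and $\delta_b^*\sim\theta_b(m_a-m_b)\cdot y$, so that $n\delta_*\to\infty$. Setting $\delta_a=0$ in \eqref{delta}, we find
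\[
n\psi(y)=n^{1/3}m_a\cdot s+\sum_{b\ne a}\bigl(\sigma_{ab}(m_a-m_b)\cdot s\bigr)^{3/2}+o(1),\qquad\sigma_{ab}=\theta_b\Bigl(\frac{E_{ab}}{\theta_a}\Bigr)^{2/3}.
\]
With $V_n=(N_n-nm_a)/n^{2/3}$, Lemma~\ref{L3} now gives
\[
\mathbb E\,e^{s\cdot V_n}\longrightarrow p_a\,\mathbb E\exp\Bigl(s\cdot\sum_{b\ne a}\sigma_{ab}Y_b(m_b-m_a)\Bigr).
\]
Tilt the law of $V_n$ by $e^{s_0\cdot V_n}$, for a fixed $s_0$ in the cone. The moment generating functions of the tilted laws converge near $0$, so these laws converge weakly. Undoing the tilt, we see that the law of $V_n$ converges vaguely to $p_a$ times the law in (2). The $m_a$ are distinct and $\sum p_a=1$, so these limits account for all the mass. This proves (2) and the convergence of $N_n/n$.

It remains to prove (3). The tangent space of the simplex at $t^\circ$ is $\{y:t^\circ\cdot y=0\}$. Suppose that $\sum_{a\in C}x_am_a$ is a multiple of $t^\circ$. Since $t_a^\circ\ge2/(3r)$ for $a\in C$, the form of the $m_a$ shows that the $x_a$ are all positive, all negative or all zero. So $\sum x_a=0$ forces $x=0$. Hence, for fixed $b\in C$, the functions $\psi_a-\psi_b$ with $a\in C\setminus\{b\}$ have independent differentials on the simplex.

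By Lemma~\ref{L3}, for every non-empty $C'\subseteq C$ the set $\{t:C(t)=C'\}$ is, near $t^\circ$, a non-empty $C^1$ manifold of codimension $|C'|-1$. It therefore suffices to find one field at which all colours are stable. The sets $\{t:a\in C(t)\}$ are closed by Lemma~\ref{L3}. They cover the smaller simplex on which all $t_a\ge1/(2r)$, and the $a$-th set misses the face $t_a=1/(2r)$. By the lemma of Knaster, Kuratowski and Mazurkiewicz they have a common point.
\end{proof}

\end{document}
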